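\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\sK{\mathcal K}
\def\sM{\mathcal M}
\def\sL{\mathcal L}
\def\Ent{\mathrm{Ent}}

\title{Fibered knots with small dilatation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the least dilatation of a hyperbolic fibered knot of genus $g$ in a fixed 3-manifold. In $S^3$ we find it exactly, together with the knots realizing it, for all large $g\equiv2\pmod 3$. Its $g$th power tends to $(3+\sqrt5)/2$ along these genera and stays a definite amount higher along the others. So for knots the lower limit is the value predicted by the golden ratio conjecture, but the limit does not exist. In an arbitrary closed oriented 3-manifold, the logarithm of the least dilatation is comparable to $1/g$ if and only if the manifold is a lens space. These results follow from a structure theorem: knots of large genus and small dilatation come from finitely many closed braids in a solid torus or a thickened torus.
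\end{abstract}

\section{Introduction}

A {\it fibered knot} in a closed connected oriented 3-manifold $Y$ is a knot $K$ together with a fibration of its exterior by Seifert surfaces. The knot is hyperbolic exactly when the monodromy is pseudo-Anosov. We then write $\lambda(K)$ for the dilatation and $g(K)$ for the genus of the fiber. Let $\sM_g^s$ be the mapping class group in genus $g$ with $s$ marked points, and let $\sK_g(Y)\subset\sM_g^1$ be the set of monodromies of genus $g$ fibered knots in $Y$. Put $\sK_g=\sK_g(S^3)$. For a set $\Gamma$ of mapping classes, $\lambda(\Gamma)$ is the least dilatation of its pseudo-Anosov elements ($\infty$ if there are none), and $\delta(\Gamma)=\log\lambda(\Gamma)$.

Penner \cite{Pe91} proved that $\delta(\sM_g^0)\asymp 1/g$, and McMullen \cite{Mc} asked whether $\lambda(\sM_g^0)^g$ converges. Hironaka and Kin \cite{HK} bounded this sequence by $2+\sqrt3$, using braids $\sigma_{k-1,k+1}$ on $2k+1$ strands. Hironaka \cite{Hi} lowered the asymptotic bound to $(3+\sqrt5)/2$, and the {\it golden ratio conjecture} says that this is the limit. Hironaka and Tsang \cite{HT} and Tsang \cite{Ts} proved the corresponding lower bound for maps punctured at all their singularities. Puncturing can triple the Euler characteristic, so for closed surfaces, and for knots, their work gives only the cube root of the conjectured value. For braids the problem was solved by Tsang and Zeng \cite{TZ}. For knots, Hironaka and Kin asked whether $\delta(\sM_g^1)<\delta(\sK_g)$; this is the case $s=1$ of \cite[Question 4.3]{HK}.

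Our first theorem gives the sharp bound for knots in $S^3$. Let $\Delta$ denote the full twist, and let $\lambda_k$ be the largest root of
$$t^{2k+1}-2t^{k+1}-2t^k+1.$$
Thus $\lambda_1=(3+\sqrt5)/2$, $\lambda_2\approx1.72208$, and $\lambda_k=\lambda(\sigma_{k-1,k+1})$ for $k\ge2$.

\begin{thm}\label{S3-thm}
\begin{description}
\item{(1)} For all sufficiently large $g\equiv2\pmod 3$, $\lambda(\sK_g)$ is the largest root of
$$t^{2g+2}-t^{g+2}-t^{g+1}-t^g+1.$$
It is realized only by the closure of the 3-braid $\sigma_1\sigma_2^{-1}\Delta^{(g+1)/3}$ and by its mirror image. Along these genera, $\lambda(\sK_g)^g\to(3+\sqrt5)/2$.
\item{(2)} Along the genera $g\not\equiv2\pmod 3$,
$$\liminf\lambda(\sK_g)^g=\lambda_2^2\approx2.96557,\qquad \limsup\lambda(\sK_g)^g\le\frac{5+\sqrt{21}}2.$$
\end{description}
\end{thm}

In particular $\lambda(\sK_g)^g$ does not converge, and $\lambda(\sK_g)$ is not eventually monotone. The genus 5 member of the family in (1) is the $(-2,3,7)$-pretzel knot, whose dilatation is Lehmer's number. The theorem answers the question of Hironaka and Kin outside one residue class.

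\begin{cor}\label{strict-cor}
We have $\delta(\sM_g^1)<\delta(\sK_g)$ for all sufficiently large $g\not\equiv8\pmod{15}$.
\end{cor}

In most other manifolds, even Penner's order of magnitude fails. We count $S^3$ as a lens space, but not $S^2\times S^1$.

\begin{thm}\label{lens-thm}
If $Y$ is a lens space, then $\delta(\sK_g(Y))\asymp1/g$ for large $g$. For every other closed connected oriented 3-manifold, $g\,\delta(\sK_g(Y))\to\infty$.
\end{thm}

Define the {\it normalized entropy} of a knot, and of a pseudo-Anosov braid $\beta$ on $n$ strands, by
$$\Ent(K)=(2g(K)-1)\log\lambda(K),\qquad \Ent(\beta)=(n-1)\log\lambda(\beta).$$
Let $\sL(Y)$ be the set of finite limits of sequences $\Ent(K_i)$, where the $K_i\subset Y$ are hyperbolic fibered knots with $g(K_i)\to\infty$. Put
$$E_k=2k\log\lambda_k,\qquad E_\infty=2\log(2+\sqrt3),$$
so that $E_1\approx1.9248$, $E_2\approx2.1741$ and $E_\infty\approx2.6339$.

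\begin{thm}\label{spectrum-thm}
Let $Y$ be a lens space with $|H_1(Y)|=p$. Then $\sL(Y)$ is the union of the ray $[E_\infty,\infty)$ with the set of numbers $\Ent(\beta)$, where $\beta$ is a pseudo-Anosov braid whose closure is a knot and whose number of strands is divisible by $p$. For each $C<E_\infty$, only finitely many of these numbers lie below $C$. If $p=2k+1\ge3$, then
$$\liminf_{g\to\infty}\lambda(\sK_g(Y))^g=\lambda_k^{\,k}.$$
\end{thm}

So the braids $\sigma_{k-1,k+1}$ govern the smallest dilatations in lens spaces of odd order, and the constant $2+\sqrt3$ marks the point where the spectrum becomes continuous.

All of this rests on a description of the knots themselves. A {\it pattern} is a pair $(N,J)$ in which $N$ is a solid torus or $T^2\times I$, and $J\subset N$ is a knot with hyperbolic exterior that is transverse to a fibration of $N$ by disks or annuli.

\begin{thm}\label{structure-thm}
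Given $Y$ and $C>0$, there is a finite set of patterns with the following property. If $K\subset Y$ is a hyperbolic fibered knot of sufficiently large genus with $\Ent(K)\le C$, then $(Y,K)$ is obtained from one of these patterns $(N,J)$ by Dehn filling $\partial N$.
\end{thm}

The proof starts from the finiteness theorem of Farb, Leininger and Margalit \cite{FLM}, which places a sequence of such knots on one fibered face of one manifold. Each fiber crosses the meridian of the knot once, so the limiting cohomology class vanishes on the meridian. Filling the knot back in therefore gives a fibered manifold $N$, and infinitely many long Dehn fillings of $N$ yield the same manifold $Y$. This forces the fiber of $N$ to be a disk or an annulus, and reduces the problem to braids.

Limits on fibered faces under varying Dehn fillings were used earlier in \cite{AD} and \cite{KKT}. The mapping classes in Theorem~\ref{S3-thm}(1) are among Hironaka's examples \cite{Hi}; what is new is their minimality among knots. Baker and Motegi \cite{BM} characterize braid axes within a given twist family of knots. Hirose and Kin \cite{HiK} study small dilatations of fibered double branched covers of a fixed manifold.

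We do not prove the golden ratio conjecture for closed surfaces, and our bounds on ``sufficiently large'' are not effective. The sharp constants above depend on the theorem of Tsang and Zeng, whose proof includes computer calculations. Theorems~\ref{lens-thm} and~\ref{structure-thm} do not depend on it.

Section~\ref{prelim-section} states the results we quote. Section~\ref{examples-section} constructs knots by twisting closed braids. Section~\ref{limit-section} analyzes sequences of knots with bounded normalized entropy and proves the four theorems. Section~\ref{discussion-section} proves Corollary~\ref{strict-cor}, treats links, and lists some questions.

\section{Preliminaries}\label{prelim-section}

We collect what is needed about braids (Section~\ref{braid-section}), fibered cones (Section~\ref{cone-section}), and finiteness and Dehn filling (Section~\ref{finite-section}). Two standard facts are used without comment. On a fixed surface, only finitely many dilatations lie below a given bound \cite{Iv}. Also, capping off an invariant set of boundary components, each with at least two prongs, leaves a pseudo-Anosov map pseudo-Anosov with the same dilatation \cite[Section 2.2]{HK}.

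\subsection{The braid spectrum}\label{braid-section}

For $0\le\theta<1$, let $u(\theta)$ be the unique positive solution of
$$\cosh(u/2)=2\cosh(\theta u/2).$$
The function $u$ is continuous, and increases from $u(0)=E_\infty$ to $\infty$. For $x,y\ge1$, the largest root $\lambda$ of $t^{x+y}-2t^x-2t^y+1$ satisfies
\begin{equation}\label{u-eqn}
(x+y)\log\lambda=u\left(\frac{|x-y|}{x+y}\right).
\end{equation}

\begin{thm}[Tsang--Zeng {\cite[Theorem 1.1]{TZ}}]\label{TZ-thm}
The dilatation of a pseudo-Anosov braid on $n$ strands is at least the smaller of $14.5^{1/n}$ and the largest root of $t^n-2t^{n-x}-2t^x+1$. Here $x=k$ if $n=2k+1$, and $x=2k-1$ if $n=4k$ or $n=4k+2$.
\end{thm}

The least dilatation on $2k+1$ strands is $\lambda_k$. This is classical for $k=1$, and is proved in \cite{HS} for $k=2$, in \cite{LT} for $k=3$, and in \cite[Corollary 1.2]{TZ} for $k\ge4$. It is realized by $\sigma_1\sigma_2^{-1}$ or by $\sigma_{k-1,k+1}$, and these braids close to knots. On four strands the least dilatation is $2.2966\ldots$ \cite{KLS}.

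\begin{lem}\label{gap-lem}
Let $\beta$ be a pseudo-Anosov braid on $n$ strands.
\begin{description}
\item{(1)} We have $n\log\lambda(\beta)\ge E_\infty$, and hence $\Ent(\beta)\ge(1-1/n)E_\infty$.
\item{(2)} Either $\Ent(\beta)\ge E_2$, or $n=3$ and $\beta$ is conjugate to $\sigma_1\sigma_2^{-1}\Delta^j$ for some $j\in\Z$. In the latter case $\Ent(\beta)=E_1$.
\end{description}
\end{lem}

\begin{proof}
Part (1) follows from Theorem~\ref{TZ-thm} and (\ref{u-eqn}), since $\log14.5>E_\infty$.

For $n\ge6$, part (1) gives $\Ent(\beta)>2.19>E_2$. The known minima give $\Ent(\beta)\ge E_2$ for $n=5$, and $\Ent(\beta)>2.49$ for $n=4$. The 3-strand braid group modulo $\Delta$ is $\mathrm{PSL}_2(\Z)$, and $\lambda(\beta)$ is the spectral radius of the image of $\beta$. If the trace has absolute value at least 4, then $\Ent(\beta)\ge E_\infty$. The elements of trace $\pm3$ form one conjugacy class, which contains $\sigma_1\sigma_2^{-1}$.
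\end{proof}

\subsection{Fibered cones}\label{cone-section}

Let $M$ be a compact oriented 3-manifold whose boundary is a union of tori and whose interior is hyperbolic. The following facts are due to Thurston \cite{Th1} and Fried \cite{Fr1,Fr2}.

\begin{description}
\item{(F1)} There are finitely many open convex cones in $H^1(M;\R)$, the {\it fibered cones}, whose primitive integral classes $\alpha$ are exactly the classes of fibrations with connected fiber $F_\alpha$. The Thurston norm is linear on each cone, and $\|\alpha\|=-\chi(F_\alpha)$.
\item{(F2)} Let $\lambda(\alpha)$ be the dilatation of the monodromy. Then $\Ent(\alpha)=\|\alpha\|\log\lambda(\alpha)$ extends to a positive continuous function on each cone, constant on rays. The set of unit vectors in the open cone with $\Ent\le C$ is compact.
\item{(F3)} For a boundary torus $T$, the intersection $F_\alpha\cap T$ consists of $n\ge1$ parallel circles of some slope $s$, and $\alpha(x)=\pm n\,(s\cdot x)$ for all $x\in H_1(T)$, with a sign independent of $x$. There is a class $d_T\in H_1(T)$, depending only on the cone and positive on it, such that each of these circles has $\alpha(d_T)/n$ prongs.
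\end{description}

The statement about prongs holds because all monodromies in a cone are first return maps of one flow. The class $d_T$ is the sum of the closed orbits along which the singular stable leaves meet $T$.

We need the data of two particular manifolds. For $0<a<b$, let $\lambda_{(a,b)}$ be the largest root of
$$t^{2b}-t^{b+a}-t^b-t^{b-a}+1.$$
The number $v=b\log\lambda_{(a,b)}$ solves $2\cosh v=1+2\cosh(av/b)$. Hence, for fixed $a$,
\begin{equation}\label{LT-eqn}
b\log\lambda_{(a,b)}=\log\lambda_1+O(b^{-2}).
\end{equation}

\begin{prop}[{\cite[Section 3]{Hi}}]\label{Hi-prop}
Let $M$ be the exterior of the closure of $\sigma_1\sigma_2^{-1}$ and its axis. Let $0<a<b$ be coprime. The class taking the value $\pm a$ on the meridian of the braid and $b$ on the meridian of the axis is fibered, with norm $2b$ and dilatation $\lambda_{(a,b)}$. Its fiber meets the two boundary tori in $\gcd(3,a)$ and $\gcd(3,b)$ circles, which carry in total $3b$ and $b$ prongs respectively.
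\end{prop}

\begin{prop}[{\cite[Section 3]{KT}}]\label{magic-prop}
The exterior of the 3-chain link has a fibered cone given in integral coordinates by $x,y>0$ and $x,y>z$. A primitive class $(x,y,z)$ in it has norm $x+y-z$, and its dilatation is the largest root of
$$t^{x+y-z}-t^x-t^y-t^{x-z}-t^{y-z}+1.$$
Its fiber meets the three boundary tori in $\gcd(x,y+z)$, $\gcd(y,z+x)$ and $\gcd(z,x+y)$ circles, which carry in total $x$, $y$ and $x+y-2z$ prongs respectively.
\end{prop}

\subsection{Finiteness and Dehn filling}\label{finite-section}

\begin{thm}[Farb--Leininger--Margalit {\cite[Theorem 1.1]{FLM}}]\label{FLM-thm}
Fix $C$, and consider all pseudo-Anosov maps $\Phi$ on orientable surfaces $S$ with $\chi(S)<0$ and $|\chi(S)|\log\lambda(\Phi)\le C$. After their singularities are removed, their mapping tori fall into finitely many homeomorphism classes.
\end{thm}

\begin{thm}[Thurston \cite{Th2}]\label{Dehn-thm}
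Let $X$ be a hyperbolic 3-manifold of finite volume. On each cusp in a nonempty set of cusps, choose a sequence of pairwise distinct slopes, and let $X_i$ be the filling along the $i$th slopes. Then $X_i$ is hyperbolic for large $i$, its volume is strictly less than that of $X$, and its volume converges to that of $X$.
\end{thm}

We also use the JSJ decomposition and standard properties of Seifert fibered spaces; see \cite[Chapters 1 and 2]{AFW} and \cite{Sc}.

\section{Main examples}\label{examples-section}

This section supplies the upper bounds. Section~\ref{twist-section} turns a closed braid into a family of fibered knots, and Section~\ref{family-section} applies this to particular braids.

\subsection{Twisting a closed braid}\label{twist-section}

Let $\beta$ be a pseudo-Anosov braid on $n$ strands with exponent sum $e$, and suppose that its closure $J\subset W=D\times S^1$ is a knot. Let $M_\beta$ be the exterior of $J$ in $W$, and let $m$ be the meridian of $J$. On $\partial W$ let $a=\partial D\times\{\mathrm{pt}\}$ and $b=\{\mathrm{pt}\}\times S^1$. Orient $a$ so that filling $W$ along $b-ka$ turns $J$ into the closure of $\beta\Delta^k$ in $S^3$. Orient $m$ so that $a=nm$ in $H_1(M_\beta)=\Z m\oplus\Z b$.

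Every lens space is a filling $Y=W(pb+qa)$ with $p\ge1$ and $\gcd(p,q)=1$. Twisting along a meridian disk shows that the slope
$$s_k=pb+(q-kp)a$$
gives the same manifold for every $k$. Let $J_k$ be the image of $J$ in $W(s_k)\cong Y$.

\begin{prop}\label{twist-prop}
Suppose that $p$ divides $n$. For all large $k$, the knot $J_k$ is hyperbolic and fibered, with
\begin{equation}\label{genus-eqn}
2g(J_k)-1=kn(n-1)+e-\frac np\bigl(q(n-1)+1\bigr).
\end{equation}
Moreover $\Ent(J_k)\to\Ent(\beta)$.
\end{prop}

\begin{proof}
Write $(x,y)$ for the class on $M_\beta$ with values $x$ on $m$ and $y$ on $b$. The punctured disk is the fiber of $(0,1)$. The classes
$$\alpha_k=(1,\ kn-qn/p)$$
are primitive and their rays converge to that of $(0,1)$. So for large $k$ they lie in the same fibered cone.

We have $\alpha_k(s_k)=0$. Hence the fiber meets $\partial W$ in circles of slope $s_k$, and their number is
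$$\gcd(\alpha_k(a),\alpha_k(b))=\gcd(n,\ kn-qn/p)=n/p.$$
By (F3), the number of prongs at each of these circles tends to infinity. Since $\alpha_k(m)=1$, the fiber meets the other boundary torus in a single circle, which crosses $m$ once. Capping off the circles on $\partial W$ makes $J_k$ a fibered knot with pseudo-Anosov monodromy, and
$$\lambda(J_k)=\lambda(\alpha_k),\qquad 2g(J_k)-1=\|\alpha_k\|-n/p.$$
By (F2), $\Ent(J_k)\to\Ent(0,1)=\Ent(\beta)$.

It remains to compute the norm. Take $p=1$ and $q=0$. For large $k$ the braid $\beta\Delta^k$ is positive, so Seifert's algorithm gives the fiber of its closure \cite{St}. Thus $2g(J_k)-1=e+kn(n-1)-n$, that is, $\|(1,kn)\|=e+kn(n-1)$. By linearity, $\|(x,y)\|=ex+(n-1)y$ on the whole cone. This gives (\ref{genus-eqn}) for all $p$ and $q$.
\end{proof}

\subsection{Three families}\label{family-section}

\begin{cor}\label{upper-cor}
If $Y$ is a lens space, then $g\,\delta(\sK_g(Y))$ is bounded for large $g$. For $S^3$ we have $\limsup\lambda(\sK_g)^g\le(5+\sqrt{21})/2$.
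\end{cor}

\begin{proof}
Choose a multiple $n\ge3$ of $p$. For $j\ge0$ the braid
$$\sigma_1^{2j+1}\sigma_2^{-1}\sigma_3\sigma_4^{-1}\cdots\sigma_{n-1}^{\pm1}$$
closes to a knot. It is pseudo-Anosov, by Penner's construction \cite{Pe88} applied in the double branched cover of the disk. By (\ref{genus-eqn}), its twists realize all large genera in one residue class modulo $n(n-1)/2$. Increasing $j$ by one shifts this class by one. So finitely many braids account for all large genera.

In $S^3$, use $\sigma_1\sigma_2^{-1}$, $\sigma_1^3\sigma_2^{-1}$ and $\sigma_1\sigma_2^{-3}$. They give the genera $3k-1$, $3k$ and $3k-2$. Their traces are $3$, $5$ and $5$, and $\lambda(J_k)^{g(J_k)}\to\lambda(\beta)$ for a 3-braid.
\end{proof}

Let $P_k\subset S^3$ be the closure of $\sigma_1\sigma_2^{-1}\Delta^k$. The knot $P_{-k}$ is the mirror image of $P_k$, and $P_0$ is trivial. For $k\ge1$ the braid is positive, so $P_k$ has genus $3k-1$.

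\begin{cor}\label{Pk-cor}
For large $k$, we have $\lambda(P_k)=\lambda_{(1,3k)}$, and $\Ent(P_k)\to E_1$.
\end{cor}

\begin{proof}
Here $\alpha_k=(1,3k)$. Apply Propositions~\ref{twist-prop} and~\ref{Hi-prop}.
\end{proof}

\begin{cor}\label{ray-cor}
If $Y$ is a lens space, then $[E_\infty,\infty)\subset\sL(Y)$.
\end{cor}

\begin{proof}
Let $x,y\ge2$ be coprime, and put $n=x+y$. By Proposition~\ref{magic-prop}, the fiber of $(x,y,0)$ has Euler characteristic $-n$ and has $1+1+n$ boundary circles, so it is planar. The $n$ circles lie on one torus, so the monodromy permutes them cyclically. Cap off the invariant circle with $x$ prongs. The result is a pseudo-Anosov braid $\beta$ on $n$ strands whose closure is a knot, and by (\ref{u-eqn})
$$\Ent(\beta)=(1-1/n)\,u(|x-y|/n).$$
Take $n=p\ell$ with $\ell$ a large prime, and $x\equiv1\pmod p$ not divisible by $\ell$. As $\ell\to\infty$, the fractions $x/n$ become dense in $[0,1]$. So every point of $[E_\infty,\infty)$ is a limit of the numbers $\Ent(\beta)$. These numbers lie in $\sL(Y)$ by Proposition~\ref{twist-prop}, and $\sL(Y)$ is closed by a diagonal argument.
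\end{proof}

\section{Sequences with bounded normalized entropy}\label{limit-section}

The following proposition is the main step. It is proved in Sections~\ref{class-section} and~\ref{fill-section}, and the theorems are deduced in Section~\ref{proof-section}.

\begin{prop}\label{main-prop}
Let $K_i\subset Y$ be hyperbolic fibered knots with $g(K_i)\to\infty$ and $\Ent(K_i)\to E<\infty$. Then $Y$ is a lens space. After passing to a subsequence, all the pairs $(Y,K_i)$ are fillings of one pattern $(N,J)$, and one of the following holds.
\begin{description}
\item{(a)} $N$ is a solid torus, $J$ is the closure of a pseudo-Anosov braid $\beta$ whose number of strands is divisible by $|H_1(Y)|$, and $E=\Ent(\beta)$.
\item{(b)} $N=T^2\times I$ and $E\ge E_\infty$.
\end{description}
\end{prop}

\subsection{The limiting class}\label{class-section}

We pass to subsequences freely. Let $\Phi_i$ be the pseudo-Anosov monodromy of $K_i$, and let $g_i=g(K_i)$. Drill the orbits of the interior singularities of $\Phi_i$ out of the exterior of $K_i$. By Theorem~\ref{FLM-thm}, we may assume that the result is a fixed manifold $M^\circ$, and that the boundary torus coming from $K_i$ is a fixed torus $T_0$. The exterior of $K_i$ is recovered by filling each of the other tori along the boundary slope of the fiber.

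We may assume that on each of these other tori the filling slopes are either constant or pairwise distinct. Fill the tori with constant slope, and call the result $M$. Let $T_0,T_1,\dots,T_r$ be its boundary tori. For $j\ge1$, let $s_j^i$ be the $i$th filling slope on $T_j$.

For every $i$, the manifold $M$ is the mapping torus of $\Phi_i$ with some singular orbits removed. So $M$ is hyperbolic, and it has a primitive fibered class $\alpha_i$ with
\begin{equation}\label{norm-eqn}
\lambda(\alpha_i)=\lambda(K_i),\qquad\|\alpha_i\|=2g_i-1+n_1^i+\dots+n_r^i,
\end{equation}
where $n_j^i$ is the number of boundary circles of the fiber on $T_j$.

By the Euler--Poincar\'e formula, $\Phi_i$ has at most $4g_i-3$ interior singularities. Hence $\Ent(\alpha_i)\le3\,\Ent(K_i)$, which is bounded. By (F1) and (F2), we may assume that the $\alpha_i$ lie in one fibered cone and that
$$\alpha_i/\|\alpha_i\|\longrightarrow\omega,$$
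where $\omega$ lies in the {\it open} cone.

\begin{lem}\label{meridian-lem}
We may assume that the meridian of $K_i$ is a fixed slope $m$ on $T_0$. It satisfies $\omega(m)=0$.
\end{lem}

\begin{proof}
Otherwise we may assume that the meridians are pairwise distinct. Then $Y$ is obtained, for every $i$, by filling all cusps of $M$ along sequences of pairwise distinct slopes. By Theorem~\ref{Dehn-thm}, $Y$ is hyperbolic, and its volume is both strictly less than and arbitrarily close to that of $M$. This is impossible.

The meridian crosses the fiber once, so $\alpha_i(m)=\pm1$. Since $\|\alpha_i\|\to\infty$, we get $\omega(m)=0$.
\end{proof}

\begin{lem}\label{slope-lem}
\begin{description}
\item{(1)} We have $E=\Ent(\omega)$.
\item{(2)} If $j\ge1$ and $h\in H_1(T_j)$ satisfies $\omega(h)\ne0$, then $|s_j^i\cdot h|\to\infty$.
\end{description}
\end{lem}

\begin{proof}
Fix a norm on $H_1(T_j;\R)$. The slopes $s_j^i$ are pairwise distinct, so $|s_j^i|\to\infty$.

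By (F3), $\alpha_i(x)=\pm n_j^i\,(s_j^i\cdot x)$ for $x\in H_1(T_j)$. Since $\alpha_i/\|\alpha_i\|$ converges, the vectors $n_j^is_j^i/\|\alpha_i\|$ are bounded. Therefore $n_j^i/\|\alpha_i\|\to0$. By (\ref{norm-eqn}), $\Ent(K_i)/\Ent(\alpha_i)\to1$, and (1) follows from (F2).

The numbers $\alpha_i(s_j^i)$ are bounded; indeed they are zero. So every accumulation point $v$ of the unit vectors $s_j^i/|s_j^i|$ satisfies $\omega(v)=0$. Such a $v$ is not parallel to $h$, so $v\cdot h\ne0$. This proves (2).
\end{proof}

\subsection{Filling the knot back in}\label{fill-section}

Let $N$ be obtained by filling $M$ along $m$, and let $J\subset N$ be the core of the filling. Then $(Y,K_i)$ is obtained from $(N,J)$ by filling along $s_1^i,\dots,s_r^i$.

Identify $H^1(N;\R)$ with the rational subspace of $H^1(M;\R)$ consisting of the classes that vanish on $m$. Let $U$ be its intersection with our fibered cone. By Lemma~\ref{meridian-lem}, $U$ contains $\omega$. So $U$ is a nonempty open cone in $H^1(N;\R)$, and the rays of its integral classes are dense in it.

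\begin{lem}\label{fibered-lem}
Every primitive integral $\eta\in U$ is the class of a fibration of $N$ with connected fiber $\overline F_\eta$, transverse to $J$. The class $[J]\in H_1(N)$ has infinite order, and $\partial N\ne\emptyset$.
\end{lem}

\begin{proof}
By (F3), the fiber $F_\eta\subset M$ meets $T_0$ in circles of slope $m$. Capping these with meridian disks extends the fibration to $N$, with $J$ transverse to the fibers. In particular $\eta(J)\ne0$. If $N$ were closed, we would have $(N,J)=(Y,K_i)$. But $K_i$ bounds its fiber in $Y$.
\end{proof}

\begin{lem}\label{N-lem}
The manifold $N$ is a solid torus or $T^2\times I$.
\end{lem}

\begin{proof}
Fix a primitive integral $\eta\in U$. The surface $\overline F_\eta$ has nonempty boundary. If it is a disk, then $N$ is a solid torus. If it is an annulus, then $N$ is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle. We rule out the twisted $I$-bundle, and then the case $\chi(\overline F_\eta)<0$.

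The twisted $I$-bundle is Seifert fibered over a disk with two cone points of order 2, and the regular fiber $h$ spans $H_1(N;\Q)$. Thus $\omega(h)\ne0$, and $d_i=|s_1^i\cdot h|\to\infty$ by Lemma~\ref{slope-lem}. For every large $i$, the manifold $Y$ is then Seifert fibered over a sphere with cone points of orders $2,2,d_i$. Such a manifold has a finite fundamental group, which maps onto the dihedral group of order $2d_i$. This is impossible for a fixed $Y$.

Now suppose that $\chi(\overline F_\eta)<0$. Then $N$ is irreducible with incompressible boundary, and $\pi_1(N)$ contains a nonabelian free group. Cut $N$ along its JSJ tori into hyperbolic and Seifert pieces. Call a piece {\it outer} if it meets $\partial N$. There is at least one outer piece. An outer piece cannot be a solid torus, $T^2\times I$, or the twisted $I$-bundle, since it would then be all of $N$. So every outer Seifert piece has a base orbifold of negative Euler characteristic.

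Let $X$ be an outer Seifert piece, with regular fiber $h$. We claim that $\omega(h)\ne0$. Otherwise the rational subspace of $H^1(N;\R)$ vanishing on $h$ meets $U$, so it contains a primitive integral class $\eta'\in U$. The kernel of $\eta'$ on $\pi_1(N)$ is the free group $\pi_1(\overline F_{\eta'})$. Its intersection with $\pi_1(X)$ is a free group containing the nontrivial cyclic normal subgroup $\langle h\rangle$, and is therefore cyclic. Then $\pi_1(X)$ is solvable. This is absurd, because $\pi_1(X)$ maps onto the group of a hyperbolic 2-orbifold. The claim follows.

Fill $N$ along the slopes $s_j^i$, with $i$ large. By Theorem~\ref{Dehn-thm}, the outer hyperbolic pieces remain hyperbolic. By the claim and Lemma~\ref{slope-lem}, the fibration of each outer Seifert piece extends over the filling, and its base acquires cone points whose orders $|s_j^i\cdot h|$ tend to infinity. A boundary circle replaced by a cone point of order $d$ raises the orbifold Euler characteristic by $1/d$, so this number remains negative.

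All the filled pieces are therefore irreducible, with incompressible (possibly empty) boundary. The fiber slopes on the JSJ tori have not changed, so no two Seifert fibrations match across such a torus. Hence, for every large $i$, the filled pieces are the JSJ pieces of $Y$.

If some outer piece is hyperbolic, then by Theorem~\ref{Dehn-thm} the total volume of the hyperbolic pieces of $Y$ is both strictly less than and arbitrarily close to that of $N$. This is impossible. Otherwise some outer piece is Seifert fibered. Then $Y$ has Seifert pieces with hyperbolic bases having cone points of arbitrarily large order. But $Y$ has finitely many pieces, and the group of a hyperbolic base is determined by the piece: it is the quotient of the fundamental group by its maximal cyclic normal subgroup. This contradiction proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main-prop}]
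By Lemmas~\ref{fibered-lem} and~\ref{N-lem}, $(N,J)$ is a pattern, and $Y$ is a lens space or $S^2\times S^1$.

Suppose that $N$ is a solid torus. Then $U$ is a single ray. The fiber of its primitive class is a disk with $n$ holes, the monodromy is a pseudo-Anosov braid $\beta$, and $J$ is the closure of $\beta$. By Lemma~\ref{slope-lem}, $E=\Ent(\omega)=\Ent(\beta)$. The group $H_1(Y)$ is a quotient of $H_1(N)=\Z$ in which $[J]=\pm n$ vanishes. So it is finite, of order dividing $n$. This is case (a).

Suppose that $N=T^2\times I$. If $Y=S^2\times S^1$, then $s_1^i=\pm s_2^i$ in $H_1(N)$, and $[J]$ is a multiple of $s_1^i$ for every $i$. This is impossible, since $[J]\ne0$ and the slopes are pairwise distinct. So $Y$ is a lens space.

The cone $U$ is now two-dimensional. Choose pairwise distinct primitive integral classes $\eta_l\in U$ whose rays converge to that of $\omega$. The fiber $F_{\eta_l}$ is an annulus with $n_l=\|\eta_l\|$ holes, and $n_l\to\infty$. The two boundary circles of the annulus lie on different tori, so the monodromy preserves each of them. It is therefore a pseudo-Anosov braid on $n_l+1$ strands. Lemma~\ref{gap-lem}(1) gives
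$$\Ent(\eta_l)\ge\frac{n_l}{n_l+1}\,E_\infty.$$
By continuity, $E=\Ent(\omega)\ge E_\infty$. This is case (b).
\end{proof}

\subsection{Proofs of the main theorems}\label{proof-section}

\begin{proof}[Proof of Theorem~\ref{structure-thm}]
There are countably many patterns up to homeomorphism; enumerate them. If the theorem fails, then for each $i$ there is a knot $K_i\subset Y$ with $g(K_i)\ge i$ and $\Ent(K_i)\le C$ that does not come from any of the first $i$ patterns. By Proposition~\ref{main-prop}, infinitely many $K_i$ come from one pattern, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lens-thm}]
If $g\,\delta(\sK_g(Y))$ does not tend to infinity, then Proposition~\ref{main-prop} shows that $Y$ is a lens space. For a lens space, the upper bound is Corollary~\ref{upper-cor}. The lower bound holds because the limit $E=\Ent(\omega)$ in Lemma~\ref{slope-lem} is always positive.
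\end{proof}

\begin{proof}[Proof of Theorem~\ref{S3-thm}]
Fix $C<E_2$. We claim that every hyperbolic fibered knot in $S^3$ of sufficiently large genus with $\Ent(K)\le C$ is one of the knots $P_k$, $k\in\Z$. If not, apply Proposition~\ref{main-prop} to a sequence of counterexamples. Since $C<E_\infty$, we are in case (a), with $\Ent(\beta)<E_2$. By Lemma~\ref{gap-lem}(2), $\beta$ is conjugate to $\sigma_1\sigma_2^{-1}\Delta^j$. The fillings of $W$ that give $S^3$ are those along $b-ka$. So the knots of the subsequence are among the $P_k$ and their mirror images $P_{-k}$. This proves the claim.

The only genera of the nontrivial knots $P_k$ are $3|k|-1$. By Corollary~\ref{Pk-cor}, $\Ent(P_k)\to E_1<E_2$. Hence for large $g=3k-1$ the minimum is realized exactly by $P_{\pm k}$, and equals $\lambda_{(1,g+1)}$. With (\ref{LT-eqn}), this proves (1).

For $g\not\equiv2\pmod3$, the claim gives $\liminf\lambda(\sK_g)^g\ge e^{E_2/2}=\lambda_2^2$. The 5-braid $\sigma_1\sigma_2\sigma_3\sigma_4\sigma_1\sigma_2$ has dilatation $\lambda_2$ \cite{HS} and closes to a knot. By Proposition~\ref{twist-prop}, its twists have genus $10k+1$ and normalized entropy tending to $E_2$. Infinitely many of these genera are not congruent to 2 modulo 3, so equality holds. The upper limit is bounded in Corollary~\ref{upper-cor}.
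\end{proof}

\begin{proof}[Proof of Theorem~\ref{spectrum-thm}]
The description of $\sL(Y)$ follows from Propositions~\ref{main-prop} and~\ref{twist-prop} and Corollary~\ref{ray-cor}. If $\Ent(\beta)\le C<E_\infty$, then Lemma~\ref{gap-lem}(1) bounds the number of strands, so only finitely many values occur.

Let $p=2k+1\ge3$. Since $\liminf\,(2g-1)\,\delta(\sK_g(Y))=\min\sL(Y)$, we must show that this minimum is $E_k$. Among braids on $p$ strands the least normalized entropy is $E_k$, and it is realized by a braid that closes to a knot. Every other element of $\sL(Y)$ is at least $(1-\frac1{2p})E_\infty$, by Lemma~\ref{gap-lem}(1). So it suffices to show that $E_k$ is smaller than this.

Put $h=\log\lambda_k$. By (\ref{u-eqn}), $\cosh(ph/2)=2\cosh(h/2)$ and $h\le\log\lambda_1<1$. The tangent line to $\cosh$ at $E_\infty/2$ has height $2$ and slope $\sqrt3$. By convexity,
$$\frac{\sqrt3}2\,(ph-E_\infty)\le2\bigl(\cosh(h/2)-1\bigr)<\frac{2h}7 .$$
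Hence $(p-\frac12)h<E_\infty$, and
$$E_k=(p-1)h<\Bigl(1-\frac1{2p-1}\Bigr)E_\infty<\Bigl(1-\frac1{2p}\Bigr)E_\infty.\qedhere$$
\end{proof}

\section{Further discussion and questions}\label{discussion-section}

\subsection{Comparison with the mapping class group}

\begin{proof}[Proof of Corollary~\ref{strict-cor}]
Suppose first that $g\not\equiv2\pmod3$. Take $(a,b)=(3,g+1)$ in Proposition~\ref{Hi-prop}. The fiber has genus $g$. It has three boundary circles on one torus and one on the other, each with $g+1$ prongs. Capping off the three gives $\lambda(\sM_g^1)\le\lambda_{(3,g+1)}$. By (\ref{LT-eqn}), the $g$th power of this bound tends to $\lambda_1<\lambda_2^2$. Now apply Theorem~\ref{S3-thm}(2).

Suppose next that $g\equiv2\pmod3$ and $g\not\equiv8\pmod{15}$. We use the examples of \cite{AD} and \cite{KT}. The integer $k=g+2$ is prime to 15, so there is $\ell\in\{\pm1,\pm3\}$ with $2k+\ell\equiv0\pmod5$, and $\ell$ is prime to $k$. Apply Proposition~\ref{magic-prop} to the primitive class
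$$(x,y,z)=(2k+\ell,\ 2k+2\ell,\ k+2\ell).$$
Its norm is $3k+\ell$. Its fiber meets the three tori in $5$, $k+\ell$ and $1$ circles, so it has genus $k-2=g$. For large $g$, each circle has at least two prongs. The polynomial factors as
$$(t^{k+\ell}+1)(t^{2k}-t^{k+\ell}-t^k-t^{k-\ell}+1).$$
Capping off the circles on the first two tori gives $\lambda(\sM_g^1)\le\lambda_{(|\ell|,g+2)}$. By (\ref{LT-eqn}), this is less than $\lambda_{(1,g+1)}=\lambda(\sK_g)$ for large $g$.
\end{proof}

For large $g\equiv8\pmod{15}$ we know of no element of $\sM_g^1$ with smaller dilatation than the knot $P_{(g+1)/3}$.

\begin{ques}
Is $\lambda(\sM_g^1)=\lambda(\sK_g)$ for all large $g\equiv8\pmod{15}$?
\end{ques}

\subsection{Fibered links}

Let $\sK_g^s\subset\sM_g^s$ be the set of monodromies of genus $g$ fibered links in $S^3$ with $s$ components. The golden ratio bound persists.

\begin{prop}
For each fixed $s$, we have $\liminf_{g\to\infty}\lambda(\sK_g^s)^g\ge(3+\sqrt5)/2$.
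\end{prop}

\begin{proof}
Take a sequence of links with $g\to\infty$ and $(2g-2+s)\log\lambda\to E<\infty$. Construct $M$, $\alpha_i$ and $\omega$ as in Section~\ref{class-section}, now with one boundary torus for each link component. On each of these tori we may assume that the meridians are constant or pairwise distinct. By the proof of Lemma~\ref{meridian-lem}, at least one is constant, and $\omega$ vanishes on every constant meridian. Fill all the constant meridians to obtain $N$, and let $J$ be the union of the cores.

The slopes that turn $N$ into $S^3$ are boundary slopes of the fiber or meridians, so $\alpha_i$ takes the value $0$ or $\pm1$ on them. This is all that the proof of Lemma~\ref{slope-lem}(2) requires, and the proof of Lemma~\ref{slope-lem}(1) is unchanged. As before, the primitive integral classes in $U$ fiber $N$. We have $\partial N\ne\emptyset$, because $S^3$ does not fiber. So Lemma~\ref{N-lem} applies.

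The computation of $E$ in Proposition~\ref{main-prop} does not use that $J$ is connected. Thus either $E\ge E_\infty$, or $E=\Ent(\beta)$ for a pseudo-Anosov braid $\beta$. In both cases $E\ge E_1$, by Lemma~\ref{gap-lem}(2).
\end{proof}

\subsection{The upper limit and other manifolds}

By Theorem~\ref{structure-thm} and (\ref{genus-eqn}), each value below $E_\infty$ in $\sL(S^3)$ is approached only along finitely many arithmetic progressions of genera. The upper limit of $\lambda(\sK_g)^g$ therefore depends on which integers these progressions fail to cover.

\begin{ques}
Is $\limsup\lambda(\sK_g)^g\ge2+\sqrt3$? Does the sequence $\lambda(\sK_g)^g$ have infinitely many accumulation points?
\end{ques}

Our proof of Theorem~\ref{lens-thm} uses compactness and gives no rate of divergence.

\begin{ques}
If $Y$ is not a lens space, how fast does $g\,\delta(\sK_g(Y))$ grow?
\end{ques}

\end{document}
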